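\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\bit}{\{0,1\}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Check}{\textsc{Verify}}
\newcommand{\Count}{\textsc{Count}}
\newcommand{\Compare}{\textsc{Compare}}
\newcommand{\Fetch}{\textsc{Fetch}}
\newcommand{\Read}{\textsc{Read}}

\begin{document}
\title{Testing Isomorphism to Asymmetric and Concise Boolean Functions\\ via Certified Labelings}
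\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  A property of functions $\bit^n \to \bit$ is permutation-invariant if it is unaffected by renaming the variables.
  The smallest such properties are isomorphism classes.
  It was conjectured in 2012 that an isomorphism class is testable with a constant number of queries only if its members are close to being symmetric in all but a constant number of variables.
  In this paper, we disprove the conjecture.
  We first give a function whose $n!$ isomorphic copies are at pairwise distance at least $1/5$, and whose isomorphism class is nevertheless testable with a number of queries independent of $n$.
  Then we show that the phenomenon is general.
  For an absolute constant $c>0$, every permutation-invariant property that is described by circuits of size $n^c$ on $n^c$ variables becomes testable with a constant number of queries once an $n^{-c}$-fraction of the values of its members is changed.
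  Conversely, a permutation-invariant property with a constant-query tester is determined, up to the proximity parameter, by polynomially many bits.
  Our main tool lets a function certify an exact labeling of all its variables to a tester that cannot locate any of them.
\end{abstract}

\section{Introduction}
A \emph{property tester} reads a few values of a large object and decides whether the object has a given property or differs substantially from everything that has it.
A basic goal of the area is to explain which properties can be tested with a number of queries that does not grow with the object.

Our objects are Boolean functions $f:\bit^n \to \bit$ of variables $x_0,\ldots,x_{n-1}$.
The distance between two functions is $\dist(f,g) = \Pr_x[f(x) \neq g(x)]$, where $x$ is uniform.
A function is \emph{$\epsilon$-close} to a property $\calP$ if it is within distance $\epsilon$ of a member of $\calP$, and is \emph{$\epsilon$-far} from $\calP$ otherwise.
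Two properties are \emph{$\epsilon$-close} if every member of either one is $\epsilon$-close to the other.
\begin{definition}[Tester]
  A randomized algorithm with query access to $g:\bit^n \to \bit$ is an $(\epsilon',\epsilon)$-tester for $\calP$ if it accepts every $g$ that is $\epsilon'$-close to $\calP$ and rejects every $g$ that is $\epsilon$-far from $\calP$, in both cases with probability at least $2/3$.
  An $\epsilon$-tester is a $(0,\epsilon)$-tester.
\end{definition}
The algorithm may depend on $n$ and $\calP$ in any way.
A sequence of properties, one for each $n$, is \emph{locally testable} if for every $\epsilon>0$ it has $\epsilon$-testers whose query complexity is bounded independently of $n$.

Locally testable properties have been characterized for dense graphs~\cite{AFNS09} and for affine-invariant properties of functions~\cite{Yos14,TZ22}.
Much less is known for the most common symmetry of Boolean function properties, renaming of variables.
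For a permutation $\pi$, let $f^\pi(x) = f(x_{\pi(0)},\ldots,x_{\pi(n-1)})$.
A property is \emph{permutation-invariant} if it is closed under $f \mapsto f^\pi$.
Yoshida~\cite{Yos14} asked for a characterization in this setting, and suggested that local testability should come from having a ``concise'' representation, in a sense still to be formalized.

Every permutation-invariant property is a union of isomorphism classes $\{f^\pi\}_\pi$, so the first case to understand is that of a single class.
This problem, \emph{$f$-isomorphism testing}, goes back to Fischer et al.~\cite{FKRSS04}.
Call a function \emph{$t$-symmetric} if it is invariant under all permutations of some $t$ of its variables.
Blais, Weinstein, and Yoshida~\cite{BWY15} and Chakraborty, Fischer, Garc\'ia-Soriano, and Matsliah~\cite{CFGM12} independently proved that isomorphism to an $(n-O(1))$-symmetric function is locally testable.
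They proposed that there are essentially no other examples.
\begin{conjecture}[\cite{BWY15,CFGM12}]\label{con:symmetric}
  If $f_n$-isomorphism is locally testable, then for every $\epsilon>0$ there is $k$ such that each $f_n$ is $\epsilon$-close to an $(n-k)$-symmetric function.
\end{conjecture}
To our knowledge the conjecture has remained open.
Our first result is that it fails, even for functions with no approximate symmetry at all.
\begin{theorem}\label{the:asymmetric}
  There is a constant $c>0$ such that, for every sufficiently large $n$ and every $\eta \in [n^{-c},1/40]$, there is a function $f:\bit^n \to \bit$ with the following properties.
  \begin{itemize}
  \item $\dist(f^\pi,f^{\pi'}) \geq 1/5$ for all permutations $\pi \neq \pi'$.
  \item For every $\epsilon \geq 2\eta$, $f$-isomorphism has a $(c\eta\epsilon,\epsilon)$-tester with $O(1/\epsilon)$ queries.
  \end{itemize}
  If $\eta = n^{-c}$, then $f$-isomorphism has an $\epsilon$-tester with $\poly(1/\epsilon)$ queries for every $\epsilon>0$.
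\end{theorem}
By the first item, $f$ is at distance at least $1/10$ from every $2$-symmetric function.
Thus the choice $\eta=n^{-c}$ disproves Conjecture~\ref{con:symmetric}.
The choice $\eta = \epsilon/2$ shows that, for a fixed $\epsilon$, asking the tester to tolerate a small constant amount of noise does not force any symmetry either.
The function $f$ is $\eta$-close to the quadratic polynomial $x_0 + x_0x_1 + x_1x_2 + \cdots + x_{n-2}x_{n-1}$ over $\F$.

Our second result is that small circuits can take the place of symmetry.
Circuits below have arbitrary gates of fan-in two.
\begin{definition}[Concise property]
  A property $\calP$ is $s$-concise if there are $k,\ell \leq s$, a nonempty set $\Sigma \subseteq \bit^\ell$, and a function $F:\bit^k \times \bit^\ell \to \bit$ such that
  \begin{itemize}
  \item $F$ and the indicator function of $\Sigma$ have circuits with at most $s$ gates, and
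  \item $\calP$ consists of the functions $x \mapsto F(x_{i_1},\ldots,x_{i_k},\sigma)$, where $\sigma \in \Sigma$ and $i_1,\ldots,i_k$ are distinct.
  \end{itemize}
\end{definition}
Here $\sigma$ is the representation of a member of $\calP$.
Having a decision tree, a DNF, a formula, or a circuit of size $t$ is $\poly(t)$-concise.
So is being isomorphic to one given function with a circuit of size $t$, in which case $|\Sigma|=1$.
\begin{theorem}\label{the:concise->testable}
  There is a constant $c>0$ such that, for every sufficiently large $n$, every $n^c$-concise property $\calP$, and every $\eta \in [n^{-c},1/4]$, there is a permutation-invariant property $\calP'$ with the following properties.
  \begin{itemize}
  \item $\calP'$ is $\eta$-close to $\calP$. If $|\Sigma|=1$, then $\calP'$ is a single isomorphism class.
  \item For every $\epsilon \geq 2\eta$, $\calP'$ has a $(c\eta\epsilon,\epsilon)$-tester with $O(1/\epsilon)$ queries.
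  \end{itemize}
  If $\eta = n^{-c}$, then $\calP'$ has an $\epsilon$-tester with $\poly(1/\epsilon)$ queries for every $\epsilon>0$.
\end{theorem}
The constants hidden in the query bounds are absolute.
In particular, they do not depend on the size of the representation.
Passing from $\calP$ to $\calP'$ is unavoidable, since isomorphism to the parity of $k \leq n/2$ variables takes $\Omega(k)$ queries to test~\cite{BBM12,BK12}.

Some form of conciseness is also necessary, by a short counting argument.
\begin{theorem}\label{the:testable->short}
  For every $q$ there is $a$ such that the following holds for all $n \geq 2$ and $\epsilon>0$.
  The permutation-invariant properties that have a $q$-query $\epsilon$-tester can be divided into at most $2^{n^a}$ groups so that any two properties in one group are $\epsilon$-close.

  Moreover, if $q$ is fixed and $k/\log n \to \infty$, then all but an $o(1)$-fraction of the functions of $x_0,\ldots,x_{k-1}$ are $1/5$-far from every $f$ such that $f$-isomorphism has a $q$-query $1/5$-tester.
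\end{theorem}
Theorems~\ref{the:concise->testable} and~\ref{the:testable->short} together locate a threshold.
\emph{Every} function of at most $(c/2)\log_2 n$ variables is $n^{-c}$-close to a function whose isomorphism class is locally testable, while almost no function of $\omega(\log n)$ variables is close to one.

\subsection{Related work}
Kaufman and Sudan~\cite{KS08} began the systematic study of invariance in the testing of functions.
For affine-invariant properties over a fixed prime field, Hatami and Lovett~\cite{HL13} showed that local testability implies that the distance to the property can be estimated with a constant number of queries.
The characterization in~\cite{Yos14} rests on this fact.
The corresponding statement for graphs is due to Fischer and Newman~\cite{FN07}, and it is now known to hold with polynomial loss~\cite{CS26}.
Theorem~\ref{the:concise->testable}, applied to parities, shows that it fails for permutation-invariant properties, even for a single isomorphism class.

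Previous work on function isomorphism supported Conjecture~\ref{con:symmetric}.
Lower bounds are known for juntas that are far from smaller juntas~\cite{BO10}, for parities~\cite{BBM12,BK12}, and for almost all functions~\cite{ABCGM13}, and further partial results appear in~\cite{CFGM12}.
Analogues of the conjecture are true for isomorphism to a given dense graph~\cite{Fis05} or uniform hypergraph~\cite{CFGM12}.
Diakonikolas et al.~\cite{DLMORSW07} gave testers for many classes with concise representations, with query complexity that grows with the size of the representation.

We use PCPs of proximity~\cite{BGHSV06,DR06}.
Storing such a proof in a small part of the tested object is an established way to create testable properties; see Fischer and Fortnow~\cite{FF06} and Dinur, Goldreich, and Gur~\cite{DGG19}.
In those works the tester knows where each bit of the object and of the proof is located.
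Goldreich and Wigderson~\cite{GW22} transfer results from strings to unlabeled graphs by making the vertices identifiable, which costs a number of queries that grows with the graph.
Our tester never identifies a variable.

We also borrow the sum-check protocol~\cite{LFKN92} in its tensor form~\cite{Meir13}, the linearization of polynomial equations from~\cite{ALMSS98}, and the linearity and dictatorship tests of~\cite{BLR93,PRS02}.
Low-degree testing on slices of the cube is studied in~\cite{ABSSW26}; we need only a much simpler reduction to the full cube.
What is new here is the certified labeling of Sections~\ref{sec:system} and~\ref{sec:tables}, and in particular the encoding of Lemma~\ref{lem:degree}.

\subsection{Proof sketch}
We first explain why Conjecture~\ref{con:symmetric} is plausible.
Suppose that $f$ depends on many variables, and let $g$ be obtained by substituting one random variable for another.
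Typically $g$ is far from every copy of $f$, yet a constant number of queries cannot single out the two variables involved.
The one quantity that the tester knows, and that the substitution changes, is the Hamming weight $|x|$.
We make the function account for this weight exactly.

A tester for a permutation-invariant property may as well permute its input at random.
Then the weight of a query is its only absolute address.
We reserve a few residue classes of the weight and store one polynomial of bounded degree on each of them.
We call these polynomials \emph{tables}.
By self-correction, the tester can evaluate any table at any point.
Using PCPs of proximity with linear proofs, it can also check that the tables encode an exact solution of a system of polynomial equations.

We would like the system to contain $n$ affine forms $y_0,\ldots,y_{n-1}$ satisfying $|y(x)| \equiv |x| \pmod 8$ for all $x$.
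This forces $y$ to be a permutation of the variables, with no exceptions.
However, we have room for only a small power of $n$ tables, so $y$ must be compressed.
Let $\zeta_{t,\gamma}$ be linearly independent linear forms, where $t$ takes a constant number $T$ of values and $\gamma$ takes $h = n^{\Omega(1)}$ values.
The map
\[
  (E_\gamma)_\gamma \;\longmapsto\; \Bigl(\sum_\gamma \zeta_{t,\gamma}E_\gamma\Bigr)_t
\]
turns $h$ polynomials into $T$ polynomials.
The key observation is that it is injective on polynomials of degree less than $T$.
A constant tensor power of this map compresses all of $y$ into a constant number of tables.
We then check the congruence by a sum-check in which the forms $\zeta_{t,\gamma}$ play the role of the verifier's coins.

The coins are supplied by the function itself, so their independence has to be checked too.
We derive them from a short list $z$ of forms.
A dictatorship test shows that each form in $z$ is a variable or zero, and a statistical test shows that $90\%$ of them are distinct variables.
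An error-correcting code turns this into exact independence.
The system then shows that $z$ is the beginning of the permutation $y$, so \emph{all} forms in $z$ are distinct variables.

Finally, an ordinary PCP of proximity shows that the value of the input function at $x$ is $F(z(x),\sigma)$.
The bits of this proof do not have low degree, but they depend on few variables.
Hence the tester can move from $x$ to a reserved weight without changing them.

\subsection{Discussion}
Our results do not give a full characterization of locally testable permutation-invariant properties.
They rule out the conjectured one, and they show that, up to vanishing distance, the locally testable properties include all $n^c$-concise ones and have polynomial descriptions.
It would be interesting to close the gap between small circuits and short descriptions.

Our testers have two-sided error, and the noise they tolerate is smaller than the reserved fraction $\eta$.
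We do not know whether Conjecture~\ref{con:symmetric} becomes true if one asks for one-sided error, or for $(\epsilon',\epsilon)$-testers for all $\epsilon'<\epsilon$.

\subsection{Organization}
Section~\ref{sec:preliminaries} collects the known results we use.
Section~\ref{sec:system} gives a small system of equations that determines a permutation, and Section~\ref{sec:tables} shows how to test it given access to tables.
Section~\ref{sec:storing} stores the tables in one Boolean function.
We prove Theorems~\ref{the:asymmetric} and~\ref{the:concise->testable} in Section~\ref{sec:concise->testable}, and Theorem~\ref{the:testable->short} in Section~\ref{sec:testable->short}.

\section{Preliminaries}\label{sec:preliminaries}
We write $[h] = \{0,\ldots,h-1\}$ and identify $\bit$ with $\F$.
For vectors $x,x'$, we denote by $|x|$ the Hamming weight and by $x \wedge x'$ the coordinatewise product.

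\subsection{Polynomials}
Let $R$ be the ring of functions $\F^n \to \F$.
Each function has a unique multilinear expansion, and its degree is unchanged by an invertible linear change of coordinates.
The degree of an array over $R$ is the largest degree of an entry.
A \emph{linear form} has degree at most one and no constant term.

For $v = (v_0,\ldots,v_d) \in (\F^n)^{d+1}$ and $\omega \in \F^{d+1}$, let $\omega \cdot v = \sum_t \omega_t v_t$.
A function $\Phi$ has degree at most $d$ if and only if
\begin{equation}\label{eq:cube}
  \sum_{\omega \in \F^{d+1}} \Phi(x + \omega \cdot v) = 0
\end{equation}
for all $x$ and $v$.
If $v$ is uniform and $\omega \neq 0$, then $x+\omega\cdot v$ is uniform for each fixed $x$.
A nonzero polynomial of degree at most $d$ is nonzero on at least a $2^{-d}$-fraction of its domain.
\begin{theorem}[\cite{AKKLR05,BKSSZ10}]\label{the:low-degree-test}
  If~\eqref{eq:cube} fails with probability $\rho$ over uniform $x$ and $v$, then $\Phi$ is within distance $O_d(\rho)$ of a polynomial of degree at most $d$.
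\end{theorem}

\subsection{Codes and PCPs of proximity}
By the Gilbert--Varshamov bound, for every $\kappa$ there is a linear map $\F^\kappa \to \F^{10\kappa}$ that sends each nonzero vector to a vector of relative weight at least $1/4$.
We fix one for each $\kappa$ and denote all of them by $C$.
The map $C^{\otimes 5}$ has the same property with $4^{-5}$ in place of $1/4$.
We also apply these maps to arrays over $R$.

The next theorem is due to Ben-Sasson et al.\ \cite[Theorem~3.3 and Proposition~8.14]{BGHSV06}.
We need only polynomial proof length.
For the last sentence, note that a subspace of $\F^N$ is decided by a linear circuit of size $O(N^2)$.
\begin{theorem}[PCPs of proximity]\label{the:pcpp}
  There is an absolute constant $c_0$ such that, for every $\delta>0$, there is $q$ with the following property.
  Let $\calL \subseteq \F^N$ be decided by a circuit of size $S \geq N$.
  Then there is a non-adaptive verifier that makes $q$ queries to an input in $\F^N$ and a proof of length at most $S^{c_0}$, such that
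  \begin{itemize}
  \item every input in $\calL$ has a proof that is accepted with probability $1$, and
  \item if the input has relative distance more than $\delta$ from $\calL$, then every proof is rejected with probability at least $1/2$.
  \end{itemize}
  If $\calL$ is a linear subspace, then the proof can be taken to be a linear function of the input, of length at most $N^{c_0}$.
\end{theorem}

\subsection{Parameters}
Let $m \geq 2$ be an absolute constant, to be fixed in Section~\ref{sec:concise->testable}.
We set
\[
  h = \lfloor n^{1/m} \rfloor + 1, \qquad d = 20m, \qquad T = d+4, \qquad H = 10mTh, \qquad \beta = 10^{-5}.
\]
We always assume that $n$ is sufficiently large.
Constants hidden by $O(\cdot)$ may depend on $m$.
However, \emph{no exponent of $h$ in a size bound depends on $m$}.

\section{A Small System of Equations Determines a Permutation}\label{sec:system}
In this section, we construct a system in $O(h^5)$ unknowns over $R$ whose low-degree solutions, under a few side conditions, single out a permutation of all $n$ variables.

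\subsection{Digital polynomials}
Write each $j \in [h^m]$ in base $h$, with digits $j[1],\ldots,j[m]$ starting from the most significant.
Thus a vector $y=(y_j)_{j \in [h^m]}$ is an array with $m$ axes.
Note that $n < h^m$.
\begin{definition}
  A product polynomial of order $r \in \{1,2,3,4\}$ is a polynomial of the form
  \[
    M(y) = \sum_{j_1,\ldots,j_r \in [h^m]} \Bigl(\prod_{p=1}^m M_p(j_1[p],\ldots,j_r[p])\Bigr) y_{j_1}\cdots y_{j_r},
  \]
  where $M_1,\ldots,M_m:[h]^r \to \F$.
  A polynomial in $y_0,\ldots,y_{n-1}$ is digital if it is a sum of at most $m^4$ product polynomials.
\end{definition}
Let $S_r$ be the elementary symmetric polynomial of degree $r$ in $y_0,\ldots,y_{n-1}$.
By Lucas' theorem, $S_1(x)$, $S_2(x)$, and $S_4(x)$ are the three lowest binary digits of $|x|$.
\begin{lemma}\label{lem:digital}
  The polynomials $S_1$, $S_2$, $S_4$, $y_j$ for $j<n$, and $y_0 + \sum_{j=0}^{n-2} y_jy_{j+1}$ are digital.
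\end{lemma}
\begin{proof}
  Call a condition on indices \emph{simple} if it is a conjunction of $m$ conditions, the $p$-th of which involves only the $p$-th digits.
  A conjunction of simple conditions is simple, and the sum of $y_{j_1}\cdots y_{j_r}$ over a simple condition is a product polynomial.
  Each of the conditions $j<j'$, $j<n$, and $j'=j+1$ is a disjoint union of at most $m$ simple conditions, according to the first digit at which the two compared numbers differ.
  Hence $j_1<\cdots<j_r<n$ is a disjoint union of at most $m^r$ simple conditions, and $j+1=j'<n$ is a disjoint union of at most $m^2$.
  Being equal to a fixed index is a simple condition.
\end{proof}

\subsection{Compressing arrays of polynomials}
Let $z \in R^H$.
Using the code $C:\F^{mTh} \to \F^H$, define $\zeta = C^{\top} z$.
We call the entries of $\zeta$ \emph{coins}, and index them as $\zeta_{p,t,\gamma}$ with $p \in \{1,\ldots,m\}$, $t \in [T]$, and $\gamma \in [h]$.
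For each $p$, define the $R$-linear map $\calE_p:R^{[h]} \to R^{[T]}$ by
\[
  (\calE_p E)_t = \sum_{\gamma \in [h]} \zeta_{p,t,\gamma}E_\gamma.
\]
We apply $\calE_p$ to a larger array by applying it along an axis indexed by $[h]$.
Let $\calE = \calE_1 \otimes \cdots \otimes \calE_m$.
It maps $y \in R^{[h]^m}$ to an array with only $T^m$ entries.

We say that $z$ is \emph{regular} if the coins are linearly independent linear forms.
In this case we extend the coins to a system of linear coordinates on $\F^n$, and expand all functions in these coordinates.
The \emph{$p$-degree} of an array is the largest number of coins $\zeta_{p,\cdot,\cdot}$ in a monomial of one of its entries.
\begin{lemma}\label{lem:degree}
  Suppose that $z$ is regular and that $E$ is a nonzero array of $p$-degree less than $T$.
  Then $\calE_pE$ is nonzero, and $\deg(\calE_pE) = \deg(E)+1$.
\end{lemma}
\begin{proof}
  It suffices to consider $E \in R^{[h]}$.
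  Choose $\gamma$ and a monomial $\mu$ of $E_\gamma$ with $\deg(\mu) = \deg(E)$.
  Since $\mu$ contains fewer than $T$ coins $\zeta_{p,\cdot,\cdot}$, there is $t$ such that it contains none of the coins $\zeta_{p,t,\cdot}$.
  We compute the coefficient of $\zeta_{p,t,\gamma}\mu$ in $(\calE_pE)_t$.

  For $\gamma' \neq \gamma$, every monomial of $\zeta_{p,t,\gamma'}E_{\gamma'}$ contains $\zeta_{p,t,\gamma'}$, so this term contributes nothing.
  The term $\zeta_{p,t,\gamma}E_\gamma$ contributes the sum of the coefficients of $\mu$ and $\zeta_{p,t,\gamma}\mu$ in $E_\gamma$.
  The former is $1$, and the latter is $0$ because its degree exceeds $\deg(E)$.
  Hence $\deg(\calE_pE) \geq \deg(E)+1$, and the reverse inequality is clear.
\end{proof}

The next lemma certifies that an array is in the image of $\calE$ without writing down its preimage.
\begin{lemma}\label{lem:existence}
  Suppose that $z$ is regular and that $Y \in R^{[T]^m}$ has degree at most $m+1$.
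  Suppose also that, for each $p$, there is an array $V_p$ of degree at most $d$, indexed by $[T]^{p-1} \times [h] \times [T]^{m-p}$, with $\calE_pV_p = Y$.
  Then $Y = \calE y$ for some $y \in R^{[h]^m}$ of degree at most $1$.
\end{lemma}
\begin{proof}
  All tensor products in this proof are over $\F$.
  We have $R = R_1 \otimes \cdots \otimes R_m \otimes R_0$, where $R_p$ consists of the functions of the coins $\zeta_{p,\cdot,\cdot}$ and $R_0$ consists of the functions of the remaining coordinates.
  Let $G_p = R_p^{[T]}$, and let $G'_p \subseteq G_p$ be the image under $\calE_p$ of the vectors in $R_p^{[h]}$ of degree at most $d$.
  The array $Y$ is an element of $G_1 \otimes \cdots \otimes G_m \otimes R_0$.
  The equation $\calE_pV_p=Y$ shows that $Y$ lies in the subspace obtained by replacing $G_p$ with $G'_p$.
  The intersection of these $m$ subspaces is $G'_1 \otimes \cdots \otimes G'_m \otimes R_0$.
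  Thus $Y = \calE y$ for some $y$ whose $p$-degree is at most $d$ for every $p$.

  Applying $\calE_p$ does not increase the $p'$-degree for $p' \neq p$.
  If $y \neq 0$, we can therefore use Lemma~\ref{lem:degree} $m$ times to obtain $\deg(Y) = \deg(y)+m$.
\end{proof}

\subsection{The system}
Fix a digital polynomial $P$.
Let $\mathcal{M}$ be the list of product polynomials in fixed decompositions of $P$, $S_1$, $S_2$, $S_4$, and $y_0,\ldots,y_{H-1}$.
It has $O(h)$ members.

Let $M \in \mathcal{M}$ have order $r$.
We regard $y^{\otimes r}$ as an array with $m$ axes, each indexed by $[h]^r$, and $Y^{\otimes r}$ as an array with $m$ axes, each indexed by $[T]^r$.
We regard $M_p$ as a linear functional that contracts the $p$-th axis.
Then $M(y) = (M_1 \otimes \cdots \otimes M_m)y^{\otimes r}$ and $(\calE y)^{\otimes r} = (\calE_1^{\otimes r} \otimes \cdots \otimes \calE_m^{\otimes r})y^{\otimes r}$.

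The system $\calS$ has the following unknowns over $R$:
\begin{itemize}
\item $z \in R^H$, and arrays $Y,V_1,\ldots,V_m$ shaped as in Lemma~\ref{lem:existence};
\item for each $M \in \mathcal{M}$ of order $r$ and each $p$, an array $W^M_p$ indexed by $[h]^r \times ([T]^r)^{m-p}$;
\item four elements $u_1,u_2,u_4,u_P$.
\end{itemize}
Its first equations are $\calE_pV_p = Y$ for all $p$.
Next, for each $M \in \mathcal{M}$ it has the sum-check equations
\begin{equation}\label{eq:sum-check}
  \calE_1^{\otimes r}W^M_1 = Y^{\otimes r}, \qquad \calE_p^{\otimes r}W^M_p = M_{p-1}W^M_{p-1} \quad (2 \leq p \leq m).
\end{equation}
Define the \emph{value} of $M$ to be $M_mW^M_m$, and the value of a digital polynomial to be the sum of the values in its decomposition.
The last equations state that the values of $S_1,S_2,S_4,P$ are $u_1,u_2,u_4,u_P$, and that the value of $y_j$ is $z_j$ for each $j \in [H]$.

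There are $O(h^5)$ unknowns.
Each equation is a polynomial of degree at most $5$ in them, since the coins are linear in $z$.

\begin{lemma}\label{lem:weights}
  Let $y:\F^n \to \F^n$ be an affine map with $|y(x)| \equiv |x| \pmod 8$ for all $x$.
  Then $y$ is a permutation of the coordinates.
\end{lemma}
\begin{proof}
  Write $y(x) = \Lambda x + b$.
  A coordinatewise calculation shows that, at every point, the second difference of the integer-valued function $|\cdot|$ in directions $a,a'$ is congruent to $2|a \wedge a'|$ modulo $4$.
  Similarly, its third difference in directions $a,a',a''$ is congruent to $4|a \wedge a' \wedge a''|$ modulo $8$.
  Taking differences of the hypothesis, we obtain over $\F$
  \[
    \langle \Lambda a,\Lambda a' \rangle = \langle a,a' \rangle, \qquad
    \langle \Lambda a \wedge \Lambda a', \Lambda a'' \rangle = \langle a \wedge a', a'' \rangle.
  \]
  The first identity shows that $\Lambda$ is invertible, and that the right side of the second equals $\langle \Lambda(a \wedge a'),\Lambda a'' \rangle$.
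  Hence $\Lambda(a \wedge a') = \Lambda a \wedge \Lambda a'$.
  It follows that the $n$ columns of $\Lambda$ are nonzero and have disjoint supports, so $\Lambda$ is a permutation matrix.
  Finally, $|b| \equiv 0 \pmod 8$, and flipping any one coordinate of $b$ gives weight congruent to $1$.
  Thus $b=0$.
\end{proof}

\begin{proposition}\label{pro:system}
  The system $\calS$ has the following properties.
  \begin{enumerate}
  \item It has a solution of degree at most $4m$ with $z = (x_0,\ldots,x_{H-1})$, $\deg(Y) \leq m+1$, $u_P = P(x)$, and $u_r = S_r(x)$ for $r \in \{1,2,4\}$.
  \item Suppose that a solution has degree at most $d$, that $z$ is regular, that $\deg(Y) \leq m+1$, and that $u_r = S_r(x)$ for $r \in \{1,2,4\}$.
  Then there is a permutation $\pi$ with $z = (x_{\pi(0)},\ldots,x_{\pi(H-1)})$ and $u_P = P^\pi$.
  \end{enumerate}
\end{proposition}
\begin{proof}
  Suppose that the coins and an array $y$ have degree at most $1$, and let $Y=\calE y$.
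  Then the arrays
  \begin{equation}\label{eq:true-arrays}
    \overline{W}^M_p = (M_1 \otimes \cdots \otimes M_{p-1} \otimes \mathrm{id} \otimes \calE_{p+1}^{\otimes r} \otimes \cdots \otimes \calE_m^{\otimes r})\, y^{\otimes r}
  \end{equation}
  have degree at most $4m$, satisfy~\eqref{eq:sum-check}, and give $M$ the value $M(y)$.

  For the first item, take $y_j = x_j$ for $j<n$ and $y_j=0$ otherwise.
  Let $Y = \calE y$, let $V_p$ be obtained from $y$ by applying all the maps $\calE_{p'}$ with $p' \neq p$, and use~\eqref{eq:true-arrays}.

  For the second item, Lemma~\ref{lem:existence} gives $y$ of degree at most $1$ with $Y = \calE y$.
  Since $d+3<T$ and $r \leq 4$, applying Lemma~\ref{lem:degree} $r$ times shows that $\calE_p^{\otimes r}$ is injective on arrays of degree at most $d$.
  Hence~\eqref{eq:sum-check} gives $W^M_p = \overline{W}^M_p$ by induction on $p$, and the value of each $M$ is $M(y)$.
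  In particular, $S_r(y(x)) = S_r(x)$ for $r \in \{1,2,4\}$.
  By Lemma~\ref{lem:weights}, there is $\pi$ with $y_j = x_{\pi(j)}$ for all $j<n$.
  The remaining equations give $z_j = y_j$ for $j \in [H]$ and $u_P = P(y) = P^\pi$.
\end{proof}

\section{The System is Locally Testable Given Tables}\label{sec:tables}
In this section, we work in an idealized model.
A procedure is given a family of polynomials of degree at most $d$, called \emph{tables}, and may evaluate any table at any point.
We also include a string $\sigma$ of length $\ell \leq h$, which will be the representation of the tested function.
\begin{proposition}\label{pro:tables}
  There are a constant $\rho_0>0$ and two non-adaptive procedures \Check{} and \Count{}, each making $O(1)$ evaluations, for a family of polynomially many tables in $h$.
  The family includes tables $\widehat{L} = (\widehat{L}_a)_{a \in [10H]}$, $\widehat{D} = (\widehat{D}_a)_{a \in [10\ell]}$, and $\widehat{u}_P$.
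  The distribution of the evaluation points is invariant under permutations of the variables, and the following hold.
  \begin{enumerate}
  \item For every $\sigma \in \bit^\ell$ there are tables with $\widehat{L} = C(x_0,\ldots,x_{H-1})$, $\widehat{D} = C\sigma$, and $\widehat{u}_P = P$, on which \Check{} always accepts and \Count{} outputs ``zero'' with probability at most $0.37$.
  \item Suppose that \Check{} rejects with probability at most $\rho_0$ and \Count{} outputs ``zero'' with probability less than $0.4$.
  Then there are a permutation $\pi$ and $\sigma \in \bit^\ell$ such that $\widehat{u}_P = P^\pi$, and $\widehat{L}$ and $\widehat{D}$ agree with $C(x_{\pi(0)},\ldots,x_{\pi(H-1)})$ and $C\sigma$, respectively, in all but a $\beta$-fraction of their entries.
  \end{enumerate}
\end{proposition}

\paragraph{The tables.}
Let $w$ be the vector consisting of the unknowns of $\calS$, of $\ell$ further unknowns $\sigma$, and of one further unknown $w_0$, which is intended to be $1$.
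Let $X$ be an array of new unknowns, intended to be $w^{\otimes 5}$.
Pad every monomial in the equations of $\calS$ to degree $5$ with copies of $w_0$, and replace it by the corresponding entry of $X$.
We call the resulting homogeneous linear equations the \emph{linearized system}.

Write $(Cz)_a = \sum_j \theta_{a,j}z_j$.
We consider the following \emph{blocks}, each of which is a linear function of $(w,X)$:
\[
  Cw, \qquad C^{\otimes 5}X, \qquad L = Cz, \qquad D = C\sigma, \qquad Q = \Bigl(\sum_{j<j'} \theta_{a,j}\theta_{a,j'}\, z_jz_{j'}\Bigr)_{a \in [10H]}.
\]
In $Q$, the product $z_jz_{j'}$ stands for the corresponding padded entry of $X$.
We also make each of $w_0,u_1,u_2,u_4,u_P$, and each of the $T^m$ entries of $Y$, a block of length one.
The number of blocks is a constant $b$.

Repeat each block until its length is the product of the lengths of all blocks, and concatenate the results.
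Let $\calL$ be the set of strings obtained in this way from the solutions $(w,X)$ of the linearized system over $\F$.
Then $\calL$ is a linear code of length $O(h^{33})$.
Because of the first two blocks, its relative distance is at least $4^{-5}/b$, and $(w,X)$ is a linear function of the codeword.
Apply Theorem~\ref{the:pcpp} to $\calL$ with $\delta = 2^{-2d-2}\beta/b$.

There is one table for each entry of each block, denoted by putting a hat on the entry, and one table for each position of the proof.
Repeated entries share a table.
Thus at every point $x$, the tables provide an input and a proof for the verifier.

\paragraph{The procedures.}
\Check{} performs the following tests, with all points and indices chosen uniformly, and rejects if any of them fails.
\begin{enumerate}
\item[(T1)] The verifier for $\calL$ accepts the values of the tables at $x$.
\item[(T2)] At $x$, the table for $(C^{\otimes 5}X)_{a_1,\ldots,a_5}$ equals the product of the tables for $(Cw)_{a_1},\ldots,(Cw)_{a_5}$.
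\item[(T3)] $\widehat{w}_0(x)=1$, and $\widehat{u}_r(x) = S_r(x)$ for $r \in \{1,2,4\}$.
Each entry of $\widehat{Y}$ satisfies~\eqref{eq:cube} with $m+1$ in place of $d$.
\item[(T4)] $\widehat{D}_{a'}(x) = \widehat{D}_{a'}(x')$ and $\widehat{L}_a(x+x') = \widehat{L}_a(x)+\widehat{L}_a(x')$.
\item[(T5)] $\widehat{Q}_a(x+x')+\widehat{Q}_a(x)+\widehat{Q}_a(x')+\widehat{L}_a(x)\widehat{L}_a(x') = \widehat{L}_a(x \wedge x')$.
\end{enumerate}
To understand (T5), suppose that $z$ consists of linear forms and $X=w^{\otimes 5}$ with $w_0=1$.
Expanding $Q_a(x+x')$ gives
\begin{equation}\label{eq:polarization}
  Q_a(x+x')+Q_a(x)+Q_a(x')+L_a(x)L_a(x') = \sum_j \theta_{a,j}\,z_j(x)z_j(x').
\end{equation}
So (T5) compares the encodings of $z(x) \wedge z(x')$ and $z(x \wedge x')$.

\Count{} chooses a point $x$ whose coordinates are independently $1$ with probability $1/H$.
It evaluates $\widehat{L}_a(x)$ for $25$ independent uniform indices $a$, and outputs ``zero'' if all the values are $0$.

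\begin{proof}[Proof of Proposition~\ref{pro:tables}]
  For the first item, take the solution in the first item of Proposition~\ref{pro:system}, together with the constants $\sigma$ and $w_0=1$, and let $X = w^{\otimes 5}$.
  Then $X$ has degree at most $20m=d$.
  All blocks, and all positions of the proof, are linear functions of $(w,X)$, so they too have degree at most $d$.
  These tables pass (T1)--(T5).
  \Count{} outputs ``zero'' with probability at most $(1-1/H)^H + (3/4)^{25} \leq 0.37$.

  For the second item, set $\rho_0 = 10^{-4} \cdot 2^{-5d}$.
  We proceed in three steps.
  \begin{claim}\label{cla:decode}
    The linearized system has a solution $(w,X)$ over $R$ of degree at most $d$ such that, in each block, all but a $\beta$-fraction of the entries are equal to their tables as polynomials.
  \end{claim}
  \begin{proof}
    Let $\Psi(x)$ be the input that the tables provide to the verifier at $x$.
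    By (T1), $\Psi(x)$ is within relative distance $\delta$ of $\calL$ for all but a $2\rho_0$-fraction of $x$.
    For an arbitrary $x$, choose $v$ so that none of the points $x+\omega \cdot v$ with $\omega \neq 0$ is exceptional.
    By~\eqref{eq:cube}, $\Psi(x)$ is then within distance $2^{d+1}\delta$ of some codeword $\Psi^*(x)$.

    For all $x$ and $v$, the sum $\sum_\omega \Psi^*(x+\omega \cdot v)$ is a codeword of relative weight at most $2^{2d+2}\delta = \beta/b$, so it is zero.
    Hence $\Psi^*$ has degree at most $d$, and so does the corresponding pair $(w,X)$.
    Each nonzero entry of $\Psi-\Psi^*$ is nonzero at a $2^{-d}$-fraction of the points or more.
    Thus the fraction of nonzero entries is at most $2^d \cdot 2^{d+1}\delta \leq \beta/b$.
  \end{proof}
  In particular, every block of length one is equal to its table.
  \begin{claim}\label{cla:identities}
    The vector $w$ solves $\calS$, $\deg(Y) \leq m+1$, and $u_r=S_r(x)$ for $r \in \{1,2,4\}$.
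    Moreover, $\sigma$ is constant, and each $z_j$ is a variable or zero.
  \end{claim}
  \begin{proof}
    Each identity considered below has degree at most $5d$ in the sampled points.
    If it is false, then it fails with probability at least $2^{-5d}$.

    If $X \neq w^{\otimes 5}$, then (T2) fails with probability at least $2^{-5d}(4^{-5}-6\beta) > \rho_0$.
    So $X=w^{\otimes 5}$.
    By (T3), we have $w_0=1$, and hence $w$ solves $\calS$.
    The same test gives the statements about $Y$ and $u_r$.

    If $\sigma$ is not constant, or some $z_j$ is not a linear form, then (T4) fails with probability at least $2^{-5d}(1/4-\beta) > \rho_0$.
    So~\eqref{eq:polarization} applies.
    If $z_j(x)z_j(x') = z_j(x \wedge x')$ were false for some $j$, then (T5) would fail with probability at least $2^{-5d}(1/4-2\beta) > \rho_0$.
    A linear form that satisfies this identity contains at most one variable.
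  \end{proof}
  \begin{claim}\label{cla:regular}
    The vector $z$ is regular.
  \end{claim}
  \begin{proof}
    Let $H'$ be the number of distinct variables among the entries of $z$.
    \Count{} outputs ``zero'' with probability at least $(1-1/H)^{H'} - 25\beta$.
    Since $e^{-0.9}>0.406$, our assumption gives $H'>0.9H$.

    For each of these $H'$ variables, choose one index $j$ at which it occurs, and call the other $H-H'$ indices spare.
    A linear dependence among the coins is an identity $\sum_j \lambda_jz_j=0$ with $\lambda$ a nonzero codeword of $C$.
    A chosen index can lie in the support of $\lambda$ only if a spare index with the same variable does.
    Hence $|\lambda| \leq 2(H-H') < H/4$, which contradicts the distance of $C$.
  \end{proof}
  The second item of Proposition~\ref{pro:system} now completes the proof.
\end{proof}

\section{Storing Tables in a Single Function}\label{sec:storing}
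In this section, we simulate the idealized model by queries to one function $g:\bit^n \to \bit$.

Let $I$ be the index set of the tables and let $B = O(n^{1/10})$ be an odd integer.
Assign pairwise disjoint nonempty sets $\calA_i$ of residues modulo $B$ to the indices $i \in I$.
A point $x$ is \emph{reserved for $i$} if $|x| \bmod B$ lies in $\calA_i$.
We say that $g$ \emph{stores} a function $\Phi_i$ if $g=\Phi_i$ on all points reserved for $i$.
The binomial distribution is unimodal and has largest probability $O(n^{-1/2})$, so each residue is the weight modulo $B$ of at most a $2/B$-fraction of the points.

The procedure $\Fetch(i,x)$ works as follows.
If $x$ has fewer than $n/3$ zeros, it returns $0$.
Otherwise it chooses $a \in \calA_i$ uniformly and finds the unique $e \in [B]$ with $|x|+2^de \equiv a \pmod B$.
It chooses uniformly at random disjoint sets $Z_\nu$ of zero coordinates of $x$, each of size $e$, one for each nonzero $\nu \in \F^{d+1}$.
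It returns $\sum_{\omega \neq 0} g(x^\omega)$, where
\[
  x^\omega = x + \sum_{\nu :\, \langle \omega,\nu \rangle = 1} \mathbf{1}_{Z_\nu} \qquad (\omega \in \F^{d+1}).
\]
Each queried point has weight $|x|+2^de$, so it is reserved for $i$.
\begin{lemma}\label{lem:fetch}
  Let $x$ be uniform.
  \begin{enumerate}
  \item Suppose that $g$ stores $\Phi_i$, and that $\Phi_i$ has degree at most $d$ or depends only on $x_0,\ldots,x_{H-1}$.
  Then $\Fetch(i,x)$ returns $\Phi_i(x)$ with probability $1-O(HB/n)$.
  \item Fix the residue $a$ and $\omega \neq 0$.
  For every set $U \subseteq \bit^n$, the query $x^\omega$ lies in $U$ with probability at most $2B|U_a|/2^n + 1/n$, where $U_a = \{x' \in U : |x'| \equiv a \pmod B\}$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  The point $x$ has at least $n/3$ zeros with probability $1-2^{-\Omega(n)}$.
  We have $x^\omega = x+\omega \cdot v$ with $v_t = \sum_\nu \nu_t\mathbf{1}_{Z_\nu}$, so~\eqref{eq:cube} handles the case of low degree.
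  In the other case, the sets $Z_\nu$ avoid the first $H$ coordinates with probability $1-O(HB/n)$.
  Then the returned value is a sum of an odd number of copies of $\Phi_i(x)$.

  For the second item, note that $x^\omega$ is uniform conditioned on its weight.
  If its weight is $W$, then $|x|=W-2^de$ for some $e \in [B]$.
  When $|W-n/2| \leq \sqrt{n}\log n$, we have $\binom{n}{W-2^de} \leq 2\binom{n}{W}$, so each point of weight $W$ is queried with probability at most $2B/2^n$.
  The remaining weights have total probability at most $1/n$.
\end{proof}

For an arbitrary $g$, the answers of \Fetch{} need not resemble a polynomial.
The procedure $\Read(i,x)$ corrects them, using independent randomness in each of its steps.
\begin{itemize}
\item It calls $\Fetch(i,x')$ twice at a uniform point $x'$, and \emph{fails} if the answers differ.
\item It tests~\eqref{eq:cube} for $\Fetch(i,\cdot)$ at uniform $x'$ and $v$, and \emph{fails} if the sum is nonzero.
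\item Whether or not it has failed, it returns $\sum_{\omega \neq 0}\Fetch(i,x+\omega \cdot v)$ for a uniform $v$.
\end{itemize}
Every call to \Fetch{} is made at a uniformly distributed point, whatever $x$ is.
The probability $\rho_i$ that $\Read(i,x)$ fails does not depend on $x$.
\begin{lemma}\label{lem:read}
  For every $g$ and $i$, there is a polynomial $\Phi_i$ of degree at most $d$ such that, for every $x$, $\Read(i,x)$ returns $\Phi_i(x)$ with probability $1-O(\rho_i)$.
\end{lemma}
\begin{proof}
  Let $\phi(x)$ be a most likely answer of $\Fetch(i,x)$.
  If the other answer has probability $\mu \leq 1/2$, then two calls disagree with probability $2\mu(1-\mu) \geq \mu$.
  Hence $\Fetch(i,x) \neq \phi(x)$ with probability at most $\rho_i$ for a uniform $x$.
  It follows that $\phi$ violates~\eqref{eq:cube} with probability at most $(2^{d+1}+1)\rho_i$.
  By Theorem~\ref{the:low-degree-test}, $\phi$ is within distance $O(\rho_i)$ of a polynomial $\Phi_i$ of degree at most $d$.
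  So each of the calls in the last step of \Read{} agrees with $\Phi_i$ with probability $1-O(\rho_i)$, and~\eqref{eq:cube} gives the lemma.
\end{proof}

We will use Lemma~\ref{lem:read} in the following form.
Suppose that a non-adaptive procedure makes $O(1)$ calls to \Read{}, rejects whenever one of them fails, and rejects with probability at most $\rho$ overall.
For each call, the expectation of $\rho_i$ over the choice of its index $i$ is at most $\rho$.
Hence \emph{with probability $1-O(\rho)$, all the calls return values of the polynomials $\Phi_i$}.

\section{Any Concise Property is Close to a Locally Testable Property}\label{sec:concise->testable}
Theorems~\ref{the:asymmetric} and~\ref{the:concise->testable} are special cases of the following.
\begin{theorem}\label{the:main}
  There are constants $m$ and $c>0$ such that the following holds for sufficiently large $n$.
  Let $F$ and $\Sigma$ describe an $n^c$-concise property, let $P$ be digital, and let $\eta \in [n^{-c},1/4]$.
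  For $\sigma \in \Sigma$, put $f_\sigma(x) = F(x_0,\ldots,x_{k-1},\sigma)+P(x)$.
  Then there are functions $f'_\sigma$ with $\dist(f_\sigma,f'_\sigma) \leq \eta$ such that, for every $\epsilon \in [2\eta,1]$, the property
  \[
    \calP' = \{(f'_\sigma)^\pi : \sigma \in \Sigma,\ \pi \text{ a permutation}\}
  \]
  has a non-adaptive $(c\eta\epsilon,\epsilon)$-tester with $O(1/\epsilon)$ queries.
\end{theorem}
\begin{proof}
  We will have $c \leq 1/m$, so that $k,\ell \leq h$.

  \paragraph{Tables for the circuit.}
  Let $\calL'$ consist of the concatenations of $Cz$, $C\sigma$, and a bit $\chi$, each repeated to length $100H\ell$, for all $z \in \F^H$ and $\sigma \in \Sigma$ with $\chi = F(z_0,\ldots,z_{k-1},\sigma)$.
  This set is decided by a circuit of size polynomial in $h$.
  Apply Theorem~\ref{the:pcpp} to $\calL'$ with $\delta = 1/20$, and let $\Pi(z,\sigma)$ be the proof for the member of $\calL'$ determined by $z$ and $\sigma$.
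  Let $I$ index the tables of Proposition~\ref{pro:tables} together with one \emph{circuit table} for each position of $\Pi$.
  Then $|I| = O(h^{c_1})$ for an exponent $c_1 \geq 1$ that does not depend on $m$.
  We fix $m = \lceil 40c_1 \rceil$, so that $|I| \leq n^{1/20}$.
  Let $B$ be the least odd integer that is at least $4|I|/\eta$.
  Then $B = O(n^{1/10})$.

  \paragraph{The tester.}
  We implement \Check{} and \Count{} by replacing each evaluation of a table with a call to \Read{}.
  A third procedure, \Compare{}, chooses a uniform $x$ and computes $\chi = g(x)+\widehat{u}_P(x)$.
  It then runs the verifier for $\calL'$ on the input formed from $\widehat{L}(x)$, $\widehat{D}(x)$, and $\chi$.
  It obtains $\widehat{u}_P(x)$ and the required entries of $\widehat{L}(x)$ and $\widehat{D}(x)$ by \Read{}, and it obtains proof bits by calling \Fetch{} on the circuit tables at $x$.
  It rejects if the verifier rejects and $x$ is not reserved.
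  Each of the three procedures also rejects if a call to \Read{} fails.

  For a large constant $K$, the tester runs \Check{} and \Count{} $K$ times each, and runs \Compare{} $\lceil K/\epsilon \rceil$ times.
  It accepts if no run rejects and at most a $0.385$-fraction of the runs of \Count{} output ``zero''.
  It is non-adaptive, makes $O(1/\epsilon)$ queries, and treats $g$ and $g^\pi$ alike.

  \paragraph{The functions $f'_\sigma$.}
  Let $\mu_i$ be the expected number of calls $\Fetch(i,\cdot)$ in one run of each of the three procedures, and let $\mu = \sum_i \mu_i = O(1)$.
  These numbers do not depend on $g$ or on the sets $\calA_i$.
  We assign $1+\lfloor \mu_i|I|/\mu \rfloor$ residues to $i$.
  This uses at most $2|I|$ residues, so at most a $4|I|/B \leq \eta$ fraction of the points is reserved.

  The function $f'_\sigma$ agrees with $f_\sigma$ on the unreserved points.
  It stores the tables in the first item of Proposition~\ref{pro:tables}, and it stores the bits of $\Pi((x_0,\ldots,x_{H-1}),\sigma)$ as the circuit tables.

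  \paragraph{Completeness.}
  Let $g = f'_\sigma$.
  By Lemma~\ref{lem:fetch}, all calls to \Fetch{} return the stored values except with probability $O(HB/(\epsilon n)) = o(1)$.
  When they do, no run rejects.
  By Proposition~\ref{pro:tables}, the tester accepts with probability at least $0.9$ if $K$ and $n$ are large.

  Now let $g$ differ from $f'_\sigma$ on a set $U$ of density at most $c\eta\epsilon$.
  In one run of each procedure, each residue is chosen by \Fetch{} at most $\mu/|I|$ times in expectation.
  Given the index and the residue, the point at which \Fetch{} is called is uniform.
  By Lemma~\ref{lem:fetch}, the expected number of queries of the whole tester that fall in $U$ is
  \[
    O\Bigl(\frac{1}{\epsilon}\Bigr) \cdot \Bigl(\frac{B}{|I|} \cdot c\eta\epsilon + \frac{1}{n}\Bigr) = O(c) + o(1).
  \]
  This is at most $0.1$ when $c$ is small enough, so $g$ is accepted with probability at least $0.8$.

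  \paragraph{Soundness.}
  Suppose that $g$ is accepted with probability more than $1/3$.
  Then one run of \Check{} or \Count{} rejects with probability at most $2/K$, and one run of \Compare{} rejects with probability at most $2\epsilon/K$.
  If $K$ is large, then also \Count{} outputs ``zero'' with probability at most $0.39$.

  Take as tables the polynomials $\Phi_i$ of Lemma~\ref{lem:read}, and replace each call to \Read{} by an exact evaluation.
  By the remark after that lemma, \Check{} now rejects with probability $O(1/K)$, \Count{} outputs ``zero'' with probability at most $0.39+O(1/K)$, and \Compare{} rejects with probability $O(\epsilon/K)$.
  For large $K$, the second item of Proposition~\ref{pro:tables} provides $\pi$ and $\sigma$.

  Consider an unreserved point $x$, and suppose that $\sigma \notin \Sigma$ or $g(x) \neq f_\sigma^\pi(x)$.
  Since $\widehat{u}_P = P^\pi$, the triple consisting of $(x_{\pi(0)},\ldots,x_{\pi(H-1)})$, $\sigma$, and $\chi$ does not define a member of $\calL'$.
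  Therefore the input of the verifier has relative distance at least $(1/4-\beta)/3>1/20$ from $\calL'$.
  The calls to \Fetch{} on the circuit tables define a random proof that is independent of the coins of the verifier.
  So the verifier rejects with probability at least $1/2$.

  It follows that such points have density $O(\epsilon/K)$, which is at most $\epsilon/2$ for large $K$.
  Since at least $3/4$ of all points are unreserved, we must have $\sigma \in \Sigma$.
  The set of reserved points is invariant under $\pi$, and hence $\dist(g,(f'_\sigma)^\pi) \leq \epsilon/2+\eta \leq \epsilon$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{the:asymmetric} and~\ref{the:concise->testable}]
  For Theorem~\ref{the:concise->testable}, apply Theorem~\ref{the:main} with $P=0$.

  For Theorem~\ref{the:asymmetric}, apply it with $F=0$, $|\Sigma|=1$, and $P = x_0+\sum_{j=0}^{n-2}x_jx_{j+1}$, which is digital by Lemma~\ref{lem:digital}.
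  Let $f$ be the resulting function.
  A path with a marked endpoint has no nontrivial automorphism, so the $n!$ polynomials $P^\pi$ are distinct.
  They have degree two, so their pairwise distances are at least $1/4$.
  Hence the copies of $f$ have pairwise distances at least $1/4-2\eta \geq 1/5$.

  It remains to handle $\eta=n^{-c}$ and $\epsilon<2\eta$ in both theorems.
  In this range $n < (2/\epsilon)^{1/c}$, and the property has at most $2^n n!$ members.
  Query $O((n\log n)/\epsilon) = \poly(1/\epsilon)$ uniform points, and accept if some member agrees with all the answers.
  A union bound shows that this is an $\epsilon$-tester.
\end{proof}

\section{Any Locally Testable Property has a Short Description}\label{sec:testable->short}
\begin{proof}[Proof of Theorem~\ref{the:testable->short}]
  A $q$-query tester is a distribution over decision trees of depth $q$.
  The output of each tree is a Boolean function of the values at a fixed list of $J=2^q$ points.
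  For a permutation-invariant property, we may apply a uniformly random permutation to the variables before running the tester.
  The distribution of the permuted list then depends only on how many times each element of $\bit^J$ occurs as a column of the $J \times n$ matrix formed by the points.
  So there are at most $N = (n+1)^{2^J}2^{2^J}$ types of trees, and the acceptance probability of any $g$ has the form $\sum_t p_t\alpha_t(g)$.
  Here $p$ is a probability vector on the types, and $\alpha_t(g) \in [0,1]$ does not depend on the tester.

  Fix a tester for each property, round each $p_t$ down to a multiple of $1/(10N)$, and group the properties according to the rounded vector.
  There are at most $(10N+1)^N \leq 2^{n^a}$ groups, for some $a = a(q)$.
  The testers of two properties in one group have acceptance probabilities that differ by less than $1/10$ on every input.
  Thus a member of one property is accepted by the tester of the other with probability more than $1/3$, and so it is $\epsilon$-close to the other.

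  For the second statement, take $\epsilon=1/5$, and choose one isomorphism class from each group that contains one.
  Together these classes contain at most $n!\,2^{n^a}$ functions.
  Every function within distance $1/5$ of an $f$ as in the statement is within distance $2/5$ of one of them.
  The distance from a fixed function to a uniformly random function of $x_0,\ldots,x_{k-1}$ is an average of $2^k$ independent random variables in $[0,1]$ with mean $1/2$.
  By Hoeffding's inequality, it is at most $2/5$ with probability at most $e^{-2^k/50}$.
  Since $2^k$ is superpolynomial in $n$, a union bound completes the proof.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{ABCGM13} N.~Alon, E.~Blais, S.~Chakraborty, D.~Garc\'ia-Soriano, and A.~Matsliah. Nearly tight bounds for testing function isomorphism. \emph{SIAM J. Comput.}, 42(2), 2013.
\bibitem{AFNS09} N.~Alon, E.~Fischer, I.~Newman, and A.~Shapira. A combinatorial characterization of the testable graph properties: it's all about regularity. \emph{SIAM J. Comput.}, 39(1), 2009.
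\bibitem{AKKLR05} N.~Alon, T.~Kaufman, M.~Krivelevich, S.~Litsyn, and D.~Ron. Testing Reed--Muller codes. \emph{IEEE Trans. Inform. Theory}, 51(11), 2005.
\bibitem{ABSSW26} P.~Amireddy, A.~R. Behera, S.~Srinivasan, M.~Sudan, and S.~V. Willumsgaard. Low-degree testing over Boolean slices. arXiv:2608.21730, 2026.
\bibitem{ALMSS98} S.~Arora, C.~Lund, R.~Motwani, M.~Sudan, and M.~Szegedy. Proof verification and the hardness of approximation problems. \emph{J. ACM}, 45(3), 1998.
\bibitem{BGHSV06} E.~Ben-Sasson, O.~Goldreich, P.~Harsha, M.~Sudan, and S.~Vadhan. Robust PCPs of proximity, shorter PCPs, and applications to coding. \emph{SIAM J. Comput.}, 36(4), 2006.
\bibitem{BKSSZ10} A.~Bhattacharyya, S.~Kopparty, G.~Schoenebeck, M.~Sudan, and D.~Zuckerman. Optimal testing of Reed--Muller codes. In \emph{FOCS}, 2010.
\bibitem{BBM12} E.~Blais, J.~Brody, and K.~Matulef. Property testing lower bounds via communication complexity. \emph{Comput. Complexity}, 21(2), 2012.
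\bibitem{BK12} E.~Blais and D.~Kane. Tight bounds for testing $k$-linearity. In \emph{RANDOM}, 2012.
\bibitem{BO10} E.~Blais and R.~O'Donnell. Lower bounds for testing function isomorphism. In \emph{CCC}, 2010.
\bibitem{BWY15} E.~Blais, A.~Weinstein, and Y.~Yoshida. Partially symmetric functions are efficiently isomorphism testable. \emph{SIAM J. Comput.}, 44(2), 2015. Preliminary version in \emph{FOCS}, 2012.
\bibitem{BLR93} M.~Blum, M.~Luby, and R.~Rubinfeld. Self-testing/correcting with applications to numerical problems. \emph{J. Comput. System Sci.}, 47(3), 1993.
\bibitem{CS26} G.~Carenini and C.~Seth. Testing implies distance estimation with polynomial loss. arXiv:2611.04276, 2026.
\bibitem{CFGM12} S.~Chakraborty, E.~Fischer, D.~Garc\'ia-Soriano, and A.~Matsliah. Junto-symmetric functions, hypergraph isomorphism and crunching. In \emph{CCC}, 2012.
\bibitem{DLMORSW07} I.~Diakonikolas, H.~K. Lee, K.~Matulef, K.~Onak, R.~Rubinfeld, R.~A. Servedio, and A.~Wan. Testing for concise representations. In \emph{FOCS}, 2007.
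\bibitem{DGG19} I.~Dinur, O.~Goldreich, and T.~Gur. Every set in P is strongly testable under a suitable encoding. In \emph{ITCS}, 2019.
\bibitem{DR06} I.~Dinur and O.~Reingold. Assignment testers: towards a combinatorial proof of the PCP theorem. \emph{SIAM J. Comput.}, 36(4), 2006.
\bibitem{Fis05} E.~Fischer. The difficulty of testing for isomorphism against a graph that is given in advance. \emph{SIAM J. Comput.}, 34(5), 2005.
\bibitem{FF06} E.~Fischer and L.~Fortnow. Tolerant versus intolerant testing for Boolean properties. \emph{Theory Comput.}, 2, 2006.
\bibitem{FKRSS04} E.~Fischer, G.~Kindler, D.~Ron, S.~Safra, and A.~Samorodnitsky. Testing juntas. \emph{J. Comput. System Sci.}, 68(4), 2004.
\bibitem{FN07} E.~Fischer and I.~Newman. Testing versus estimation of graph properties. \emph{SIAM J. Comput.}, 37(2), 2007.
\bibitem{GW22} O.~Goldreich and A.~Wigderson. Robustly self-ordered graphs: constructions and applications to property testing. \emph{TheoretiCS}, 1, 2022.
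\bibitem{HL13} H.~Hatami and S.~Lovett. Estimating the distance from testable affine-invariant properties. In \emph{FOCS}, 2013.
\bibitem{KS08} T.~Kaufman and M.~Sudan. Algebraic property testing: the role of invariance. In \emph{STOC}, 2008.
\bibitem{LFKN92} C.~Lund, L.~Fortnow, H.~Karloff, and N.~Nisan. Algebraic methods for interactive proof systems. \emph{J. ACM}, 39(4), 1992.
\bibitem{Meir13} O.~Meir. IP = PSPACE using error-correcting codes. \emph{SIAM J. Comput.}, 42(1), 2013.
\bibitem{PRS02} M.~Parnas, D.~Ron, and A.~Samorodnitsky. Testing basic Boolean formulae. \emph{SIAM J. Discrete Math.}, 16(1), 2002.
\bibitem{TZ22} J.~Tidor and Y.~Zhao. Testing linear-invariant properties. \emph{SIAM J. Comput.}, 51(4), 2022.
\bibitem{Yos14} Y.~Yoshida. A characterization of locally testable affine-invariant properties via decomposition theorems. In \emph{STOC}, 2014.
\end{thebibliography}

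\end{document}
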